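# Convergence of planar hypermaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that large random planar hypermaps, that is, properly face-bicolored maps, converge to the Brownian map for all regular critical Boltzmann weights. This covers Eulerian $p$-angulations and $p$-constellations for every $p\ge3$, uniform Eulerian maps, and maps with bounded face degrees carrying an antiferromagnetic Ising model. The convergence holds jointly for the oriented pseudo-distance, the graph distance, first-passage percolation and the Riemannian metric, which are all asymptotically proportional. In place of an exactly solvable layer decomposition, the proof uses stopping lines of a branching random walk.

## 1. Introduction

### 1.1. Context

A **hypermap** is a planar map whose faces are colored black and white, so that every edge separates the two colors. Hypermaps include ordinary maps (thicken each edge into a black digon), Eulerian triangulations and constellations. They are also the diagrams of the two-matrix model; see [AB25] for an overview.

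Since the theorems of Le Gall [LG13] and Miermont [Mie13], many families of ordinary maps have been shown to converge to the Brownian map [BJM14, Abr16, AA21, Stu26]. Most proofs encode the map by a labeled tree. Hypermaps have such encodings too [BDG04, AB25], but their labels record an **oriented pseudo-distance**. Two geodesics towards the same point do not form an oriented path, so the upper bound that usually identifies the limit is lost.

Carrance [Car19] overcame this for Eulerian triangulations, by showing that the oriented and usual distances are asymptotically proportional. She also asked about other families, such as Eulerian quadrangulations. Her proof follows the method of Curien and Le Gall [CLG19], which rests on Krikun's skeleton decomposition [Kri05] and on explicit formulas for the associated branching process. The results of the same type for quadrangulations [Leh19] and simple triangulations [AFL22, Stu22] use this method as well. Local limits of the duals of Eulerian $p$-angulations were studied recently in [Tok26]. To our knowledge, however, Eulerian triangulations were the only hypermaps with a known scaling limit, apart from those that reduce to ordinary maps.

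We treat here all regular critical weights, with no bound on the degrees of either color.

### 1.2. Outline

Let $M_n$ be a Boltzmann hypermap of size $n$, with weights $q_k^\bullet$ and $q_k^\circ$ for black and white faces of degree $k$. Let $d$ be its graph distance and $\vec d$ its oriented pseudo-distance. The precise definitions are in Section 2. Our main result is Theorem 3.1, of which the following is a short version.

**Theorem 1.1.** *If the weights are regular critical, there is a constant $\mathbf a>0$ such that*
$$n^{-1/4}\cdot(V(M_n),d)\xrightarrow[n\to\infty]{(d)}\mathbf a\cdot(\mathbf m_\infty,D^*)$$
*for the Gromov–Hausdorff distance, where $(\mathbf m_\infty,D^*)$ is the Brownian map. This applies in particular to:*

*(a) hypermaps with $n$ vertices, for any finitely supported weights such that $q_1^\bullet=q_1^\circ=0$, $q_2^\bullet q_2^\circ<1$, and some hypermap with at least three vertices has positive weight; for instance, uniform Eulerian $p$-angulations, for every $p\ge3$;*

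*(b) uniform $p$-constellations with $n$ black faces;*

*(c) uniform Eulerian maps with $n$ edges.*

We will deduce this from a comparison of $\vec d$ with an arbitrary **local metric** $\delta$ (Definition 2.2). The graph distance, the Riemannian metric, and first-passage percolation with weights in $[\kappa,1]$, $\kappa>0$, are all local metrics.

**Theorem 1.2.** *For regular critical weights and any local metric $\delta$, there is a constant $\mathbf c\in(0,1]$ such that, for every $\varepsilon>0$,*
$$\mathbb P\Big(\sup_{x,y\in V(M_n)}|\delta(x,y)-\mathbf c\,\vec d(x,y)|>\varepsilon n^{1/4}\Big)\xrightarrow[n\to\infty]{}0 .$$

Section 2 encodes hypermaps by a single-type branching random walk. Section 3 derives the convergence from Theorem 1.2, as in [Car19], using Le Gall's re-rooting argument [LG13]. Section 4 gathers estimates and shows that (a)–(c) are regular critical.

In Section 5, we cut the map into layers along stopping lines. These layers are not independent, because faces overshoot the lines. We restore a canonical law by waiting for each branch to hit a level exactly. Section 6 shows by renormalization that large faces do not make $d$ much smaller than $\vec d$. Section 7 proves Theorem 1.2, and Section 8 treats the Riemannian metric and the Ising model.

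The plan of Section 7 comes from [CLG19]: a point-to-line time constant, coalescence of geodesics, then absolute continuity. Excluding short cycles by a volume bound is in the spirit of [LG07]. As in [Car19], we do not compute $\mathbf c$.

## 2. Structure of hypermaps and bijection with trees

### 2.1. Basic definitions

We orient each edge of a hypermap so that its black face is on its left. Every face is then bounded by a directed cycle, and any orientation with this property determines a coloring. We let $\vec d(x,y)$ be the minimal length of a directed path from $x$ to $y$. A hypermap is **rooted** if it has a distinguished edge, and **pointed** if it has a distinguished vertex $v_*$.

In an **Eulerian $p$-angulation**, all faces have degree $p$. In a **$p$-constellation**, black faces have degree $p$ and white faces have degrees divisible by $p$. Rooted **Eulerian maps** (maps with even vertex degrees) are the same as rooted hypermaps.

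**Definition 2.1.** Fix $t>0$ and nonnegative weights $q_k^\bullet,q_k^\circ$. The weight $W(m)$ of a hypermap $m$ is $t^{\#V(m)}$ times the product of the weights of its faces. Its **size** is its number of vertices, edges, faces or black faces; we fix one of these choices. The **Boltzmann hypermap** $M_n$ is a rooted hypermap of size $n$, sampled proportionally to $W$. Limits are taken along the integers $n$ for which it exists.

**Definition 2.2.** Fix $\kappa>0$. View the boundary of each face of degree $k$ as the circle $\mathbb R/k\mathbb Z$, with arc distance $|x-y|$. Give it an independent random metric $\omega$ such that
$$\kappa|x-y|\le\omega(x,y)\le|x-y|.$$
The law of $\omega$ depends only on the color and degree of the face, and is invariant under integer rotations. The **local metric** $\delta(x,y)$ is the infimum of the total costs of the finite chains of moves from $x$ to $y$, each move joining two boundary points of one face at cost $\omega$.

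Thus $\kappa d\le\delta\le d$. The letters $c,C$ denote positive constants that depend only on the weights, the choice of size and $\kappa$. A sequence of events is **negligible** if its probability is $O(n^{-K})$ for every $K$.

### 2.2. Bijection with trees

A **word** is a finite path on $\mathbb Z$ with steps $\pm1$, pictured as a chain of unit segments with a height function $h$. The segments are its **letters**, $\mathsf U$ or $\mathsf D$, and their endpoints are its **corners**. The **level** of a letter is the height of its upper end. We write $\#w$ for the number of letters $\mathsf D$ of $w$. A word is **cyclic** if its two ends are identified. In a cyclic word, the letters $\mathsf U$ and the letters $\mathsf D$ have the same levels, counted with multiplicity.

**Definition 2.3.** A **cell** is a polygon whose boundary is a cyclic word, up to translation, dissected by non-crossing oriented chords. Loops and parallel chords are allowed. The sides are oriented downwards, $h$ must not decrease along any chord, and every region must be bounded by a directed cycle. Cells are rooted at a letter $\mathsf U$.

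For a cell $g$, let $k(g)$ be its number of letters $\mathsf D$, and let $|g|$ be $k(g)$ plus its number of chords. Let $W(g)$ be the product of the weights of its regions, colored according to their orientation.

By a **tree** we mean a finite plane tree in which each node has a type. The type is either $\dagger$, for a leaf, or a cell $g$, for a node with $k(g)$ children. We set $k(\dagger)=|\dagger|=0$ and $W(\dagger)=t$.

We **grow** a tree on a letter $\mathsf D$ as follows. First **expand** the letter according to the type of the root. If this type is $\dagger$, the letter stays as it is for good. Otherwise, glue the root side of the cell onto it, so that it is replaced by the other sides of the cell. Then grow the subtrees on the new letters $\mathsf D$, from left to right. Every node thus has a letter, hence a level.

Growing a tree on each $\mathsf D$ of a word $w$ produces a new word, the **frontier**. We **zip** the frontier by identifying two of its points when they have the same height and the frontier does not go lower between them. In the cyclic case, either arc may be used. We denote the resulting space by $\Sigma(w)$.

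An edge $x\to y$ of a pointed hypermap is **descending** if $\vec d(y,v_*)=\vec d(x,v_*)-1$.

**Proposition 2.4.** *Grow a tree on the cyclic word $\mathsf{DU}$ with heights $0,-1$, and zip. This is a bijection from the trees with at least two nodes onto the pointed hypermaps with a marked descending edge. We have $h-\min h=\vec d(\cdot,v_*)$. The leaves correspond to the vertices other than $v_*$, through the upper ends of their letters, and $W(m)=t\prod_uW(g_u)$, where $g_u$ is the type of the node $u$.*

*Proof.* If we forget the chords, this is the slice decomposition of bipartite maps [BG12, Appendix A], [Bou19, Chapter 2]. Cutting along a leftmost geodesic turns a pointed bipartite map with a marked edge, bijectively, into an elementary slice with at least one face. Such a slice consists of the face adjacent to its base, and of one elementary slice, possibly reduced to an edge, on each letter $\mathsf D$ of that face. These slices are glued along their geodesic boundaries. By induction on the tree, the two boundaries of a slice consist of the letters $\mathsf D$, respectively $\mathsf U$, left unmatched by zipping. Hence the gluing is exactly our zipping.

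Now, the descending edges of a pointed hypermap form a connected spanning bipartite map, in which the distance to $v_*$ is $\vec d(\cdot,v_*)$. The other edges turn its faces into cells. Conversely, turning the faces of a pointed bipartite map into cells gives a hypermap. In this hypermap, $h$ decreases by at most $1$ along each edge, and by exactly $1$ along some edge out of each vertex other than $v_*$. Thus $h-\min h=\vec d(\cdot,v_*)$, and the descending edges are the original ones. ∎

Let $\Psi(R,z)=\sum_gW(g)R^{k(g)}z^{|g|}$, the sum being over rooted cells.

**Definition 2.5.** The weights are **regular critical** if there are $R>0$ and $z>1$ such that
$$t+\Psi(R,1)=R,\qquad\partial_R\Psi(R,1)=1,\qquad\Psi(R,z)<\infty .$$

We assume this from now on, except in Section 4.2. Then $\mu(g)=W(g)R^{k(g)-1}$ is a probability measure on types. Under $\mu$, the variable $k$ has mean $1$ and variance $\sigma^2\in(0,\infty)$, and $|g|$ has an exponential moment. Let $\mathbf P$ be the law of the Galton–Watson tree $T$ with i.i.d. types of law $\mu$. A tree coding the hypermap $m$ has probability $W(m)/(tR)$.

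Let $\pi(j)$ be the expected number of children of a node whose level exceeds that of the node by $j$. This probability measure has exponential tails. It is symmetric, because the root of a cell is uniform among its letters $\mathsf U$, whose levels are those of its letters $\mathsf D$. We write $\beta^2$ for its variance.

Moreover, $\pi(1)>0$. Otherwise every cell of positive weight would have a single level, and any two vertices of a hypermap of positive weight would be adjacent. This is impossible by planarity, since $T$ can have arbitrarily many leaves.

### 2.3. Convergence of the labeled trees

Each of our sizes is an additive functional $\|T\|=\sum_u\zeta(g_u)$, up to a shift by $1$ for vertices, which we ignore. Let $\bar\zeta$ be the mean of $\zeta$ under $\mu$, and set
$$\mathbf P_n=\mathbf P(\,\cdot\mid\|T\|=n),\qquad\bar n=\lfloor n/\bar\zeta\rfloor,\qquad\gamma=\Big(\frac{4\beta^4}{\sigma^2\bar\zeta}\Big)^{1/4}.$$
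We write $\rho$ for the origin of the marked edge, and $H=\vec d(\rho,v_*)=-\min h$.

The series $f(x)=\mathbf E[x^{\|T\|}]$ solves $f=\sum_g\mu(g)x^{\zeta(g)}f^{k(g)}$, whose right-hand side is analytic near $(1,1)$. Let $\varpi$ be the span of $\|T\|$. On the unit circle, $|f|<1$ away from the $\varpi$-th roots of unity, so $f$ is analytic there. The smooth implicit-function schema [FS09, Section VII.4] gives, along the admissible residue class,
$$\mathbf P(\|T\|=n)\sim\varpi\sqrt{\bar\zeta/(2\pi\sigma^2)}\;n^{-3/2}.\tag{1}$$
In particular, events that are negligible for $\mathbf P$ are negligible for $\mathbf P_n$.

In depth-first order, the types form the beginning of an i.i.d. sequence. Outside a negligible event, the first $n^2$ types satisfy $|g|\le\log^2n$, and for all $i$ the $i$-th partial sum of any fixed functional $\zeta'\le C(1+|g|)$ is within $(i\vee n)^{2/3}$ of its mean. We call this the **law of large numbers**. Under $\mathbf P_n$, it shows that $T$ has $\bar n+O(n^{2/3})$ nodes, that the leaves are evenly spread, and that the numbers $V,E,E^\downarrow$ of vertices, edges and descending edges are asymptotic to positive multiples of $n$.

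**Lemma 2.6.** *Point $M_n$ at a uniform vertex and forget its root. The resulting law and the law of the pointed hypermap under $\mathbf P_n$ are at total variation distance $o(1)$. Events that are negligible for the second are negligible for the first.*

*Proof.* The density of the first law with respect to the second is proportional to $nE/(VE^\downarrow)$. Outside a negligible event, this quantity converges uniformly to a positive constant. Its second moment under $\mathbf P_n$ is at most polynomial in $n$. Indeed, $E/E^\downarrow$ is at most twice the supremum of the running averages of the $|g|$, which is square integrable under $\mathbf P$. The Cauchy–Schwarz inequality gives both claims. ∎

Let $C(i)$ and $L(i)$ be the generation and the level of the node visited at time $i$ by the contour of $T$. Let $C_{(n)}$ and $L_{(n)}$ be these functions, interpolated, reparametrized by $[0,1]$, and divided by $2\sqrt{\bar n}/\sigma$ and $\gamma n^{1/4}$ respectively. Let $\mathbf e$ be a standard Brownian excursion. Given $\mathbf e$, let $Z$ be the continuous centered Gaussian process with $\mathrm{Cov}(Z_\alpha,Z_{\alpha'})=\min_{[\alpha,\alpha']}\mathbf e$.

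**Proposition 2.7.** *Under $\mathbf P_n$, the pair $(C_{(n)},L_{(n)})$ converges in distribution to $(\mathbf e,Z)$, for the uniform topology.*

*Proof.* When the size is the number of nodes, this is [ADGM25, Theorem 1.1]. That theorem requires a critical offspring law with nonzero variance and finite third moment, a centered law $\pi$ with finite variance, and a tail $o(y^{-4})$ for the largest displacement from a node to its children. All of this holds here.

The theorem also assumes aperiodicity. In the periodic case, we replace $\mu$ by its even mixture with an idle type, which has one child, has size $0$, and leaves its letter unchanged. This alters neither the random hypermap nor $\gamma$, and affects none of the arguments below.

We pass to other sizes by absolute continuity, much as in [Kor12, Abr16]. Fix $\theta\in(0,1/4)$. The **prefix** of $T$ is the list of the types of its first $\lfloor(1-\theta)\bar n\rfloor$ nodes. It leaves some number $k$ of subtrees to be grown. Call it **$\lambda$-good** if $\lambda\le k/\sqrt{\bar n}\le1/\lambda$ and its size is $(1-\theta)n+O(n^{2/3})$. By (1) and Gnedenko's local limit theorem for the stable law of index $1/2$ [IL71, Section 4.2], the density of the prefix under $\mathbf P_n$ with respect to $\mathbf P$ is, uniformly on $\lambda$-good prefixes,
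$$\frac{\mathbf P(\|T_1\|+\dots+\|T_k\|=n-\|\text{prefix}\|)}{\mathbf P(\|T\|=n)}\sim k\,\theta^{-3/2}\exp\Big(-\frac{k^2}{2\sigma^2\theta\bar n}\Big).\tag{2}$$
The lattice condition is automatic, since the prefix and any $k$ trees form a tree.

The same formula holds for $T$ conditioned to have $\bar n$ nodes. Under that conditioning, the Łukasiewicz path converges to a multiple of $\mathbf e$, so the prefix is $\lambda$-good with probability close to $1$ when $\lambda$ is small. The two laws of the prefix are therefore at total variation distance $o(1)$. This proves the convergence on $[0,1-2\theta]$. Exploring the tree from right to left proves it on $[2\theta,1]$, which controls the processes near time $1$. ∎

To each contour time $i$, we associate a corner $x_i$. It is the start of the letter of the current node if this node is visited for the first time, and otherwise the end of the letter of the child just left. Let $\Delta=2\max_u|g_u|$, which is $O(\log^2n)$ outside a negligible event. The corners $x_i$ advance along the frontier by at most $\Delta$ letters at a time, and $|h(x_i)-L(i)|\le\Delta$.

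Let $\check L(i,j)$ be the larger of the minima of $L$ on the two arcs between $i$ and $j$. Descending along the zipped frontier from $x_i$ and from $x_j$, we reach a common vertex $y$ with
$$\vec d(x_i,y)+\vec d(x_j,y)\le L(i)+L(j)-2\check L(i,j)+6\Delta .\tag{3}$$
Since the leaves are evenly spread, Proposition 2.7, the bound (3) and the continuity of $Z$ give the following.

**Corollary 2.8.** *(i) The empirical law of $\vec d(x,v_*)/(\gamma n^{1/4})$ over the vertices $x$ converges in distribution to the occupation measure of $Z-\min Z$.*

*(ii) For all $\varepsilon,\varepsilon'>0$, there is $b>0$ such that, for large $n$, with probability at least $1-\varepsilon'$, every $d$-ball of radius $\varepsilon n^{1/4}$ contains at least $bn$ vertices.*

## 3. Convergence to the Brownian map

For $\alpha\le\alpha'$ in $[0,1]$, set
$$D^\circ(\alpha,\alpha')=Z_\alpha+Z_{\alpha'}-2\max\Big(\min_{[\alpha,\alpha']}Z,\ \min_{[\alpha',1]\cup[0,\alpha]}Z\Big).$$
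Let $D^*$ be the largest pseudo-metric that is bounded by $D^\circ$ and vanishes whenever $\mathbf e_\alpha=\mathbf e_{\alpha'}=\min_{[\alpha,\alpha']}\mathbf e$. The **Brownian map** is the quotient $\mathbf m_\infty=[0,1]/\{D^*=0\}$, with the distance $D^*$ and the image of Lebesgue measure. If $U,U'$ are independent and uniform on $[0,1]$, re-rooting invariance [LG10, LG13] gives
$$D^*(U,U')\overset{(d)}=Z_U-\min Z.\tag{4}$$
Finally, set $\overleftrightarrow d(x,y)=\frac12(\vec d(x,y)+\vec d(y,x))$.

**Theorem 3.1.** *Consider regular critical weights and a local metric $\delta$, with constant $\mathbf c$. Equipped with the uniform measure on vertices, the spaces*
$$\Big(V(M_n),\ \frac{\overleftrightarrow d}{\gamma n^{1/4}}\Big)\qquad\text{and}\qquad\Big(V(M_n),\ \frac{\delta}{\mathbf c\,\gamma n^{1/4}}\Big)$$
*converge jointly in distribution to the same Brownian map, for the Gromov–Hausdorff–Prokhorov distance. Moreover, $n^{-1/4}\sup_{x,y}|\vec d(x,y)-\vec d(y,x)|\to0$ in probability.*

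*Proof.* We use Theorem 1.2, whose proof in Sections 4–7 does not rely on this section. As $\delta$ is symmetric, that theorem gives the last assertion, and reduces the first to the case of $\delta$. By Lemma 2.6, we may work under $\mathbf P_n$.

Let $D_{(n)}$ be the function $(i,j)\mapsto\delta(x_i,x_j)/(\mathbf c\gamma n^{1/4})$, interpolated and reparametrized by $[0,1]^2$. It is tight by (3). Along a subsequence, we may thus assume that $(C_{(n)},L_{(n)},D_{(n)})$ converges almost surely to $(\mathbf e,Z,D)$, where $D$ is a continuous pseudo-metric.

Applying Theorem 1.2 to the two terms on the left of (3) gives $D\le D^\circ$. If $\mathbf e_\alpha=\mathbf e_{\alpha'}=\min_{[\alpha,\alpha']}\mathbf e$, then $(\alpha,\alpha')$ is a limit of rescaled pairs of visits to a single node. The corresponding corners lie on one cell, so $D(\alpha,\alpha')=0$. Hence $D\le D^*$.

By Lemma 2.6, the distance between two uniform vertices has asymptotically the same law as the distance from a uniform vertex to $v_*$. Corollary 2.8 (i), Theorem 1.2 and (4) then show that $D(U,U')$ and $D^*(U,U')$ have the same law. Thus $D=D^*$ almost everywhere, and everywhere by continuity.

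Every vertex is within distance $\Delta$ of some $x_i$, and the leaves are evenly spread along the contour. The uniform convergence of $D_{(n)}$ to $D^*$ therefore implies the stated convergence. ∎

**Example.** For Eulerian $p$-angulations, every cell consists of two faces and has boundary $\mathsf D^{p-1}\mathsf U^{p-1}$ (see Section 4.2). If the size counts black faces, then $\sigma^2=p-2$, $\beta^2=p(p-2)/6$ and $\bar\zeta=1/(p-1)$, so that
$$\gamma=\big(p^2(p-1)(p-2)/9\big)^{1/4}.$$
For $p=3$ this is $2^{1/4}$, a factor which is omitted from the normalization displayed in [Car19]. Since $\vec d(x,y)+\vec d(y,x)\le p\,d(x,y)$, the constant of the graph distance lies in $[2/p,1]$.

## 4. Technical preliminaries

### 4.1. Estimates on the branching random walk

Let $(\xi_i)$ be the random walk with step law $\pi$. It is symmetric and irreducible, with exponential tails. We use three classical facts (see [LL10, Chapters 4 and 5]), for a starting point in $[-b,b]$ with $b\ge1$:

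- the overshoot at the first passage below any lower level has an exponential tail, uniformly in that level;
- the hitting time of $0$ exceeds $j$ with probability at most $Cb/\sqrt j$;
- the walk enters $(-\infty,-r]$ before hitting $0$ with probability at most $Cb/r$.

For a nonempty set $A\subset\mathbb Z$, the **stopping line** of $A$ is the set of nodes whose level is in $A$, and which have no strict ancestor with this property. Given what precedes them, these nodes carry independent copies of $T$. The **many-to-one formula** states that the expected sum, over the stopping line, of a function $F$ of the ancestral levels is $\mathbb E[F(\xi_0,\dots,\xi_\tau)]$, where $\tau$ is the hitting time of $A$. In particular, the cardinality $Q$ of the stopping line has mean $1$.

**Lemma 4.1.** *Let the root of $T$ have level $0$.*

*(i) The probability $u(r)$ that some node has level at most $-r$ is at most $Cr^{-2}$.*

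*(ii) Call $T$ **$s$-plump** if it has at least $s^4$ leaves, all its levels lie in $[-Ks,Ks]$, and some level is at most $-s$. For a suitable constant $K$ and all large $s$, this has probability at least $cs^{-2}$.*

*(iii) If $A$ meets $[-b,b]$, then $\mathbf E[Q;Q>y]\le C(b^2/y)^{1/3}$.*

*Proof.* (i) By Kolmogorov's estimate, $T$ reaches generation $\theta r^2$ with probability at most $C/(\theta r^2)$. Consider the stopping line of $(-\infty,-r/2]$. It has a node below $-2r/3$ with probability at most $Ce^{-cr}$. By the many-to-one formula and Doob's inequality, its expected number of nodes before generation $\theta r^2$ is at most $4\beta^2\theta$. Taking $4\beta^2\theta=1/18$, we get
$$u(r)\le Cr^{-2}+u(r/3)/18 .$$
It follows that $r^2u(r)$ is bounded.

(ii) By (1), the number of leaves lies in $[s^4,2s^4]$ with probability at least $cs^{-2}$. Apply Proposition 2.7 to the number of leaves, and recall that $\min Z$ has unbounded support.

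(iii) By the spinal decomposition, $\mathbf E[Q;Q>y]$ is the probability that $Q>y$ in a tree with a spine that follows $\xi$ until time $\tau$. At each step, the spine has on average $\sigma^2$ siblings. They carry ordinary trees, each of which contributes $1$ to $Q$ on average. For $y\ge2$, the probability is therefore at most $Cb/\sqrt j+Cj/y$ for every $j$. Take $j=\lceil(by)^{2/3}\rceil$. ∎

### 4.2. Enumeration results

**Proposition 4.2.** *The models (a), (b) and (c) of Theorem 1.1 are Boltzmann hypermaps with regular critical weights.*

*Proof.* In (b) and (c), we start with weight $1$ for all allowed faces. We will prove the following property:

$(\star)$ if $R,z>0$ and $\partial_R\Psi(R,z)<\infty$, then $\Psi$ is finite in a neighborhood of $(R,z)$.

Let us first see why it suffices. In all three cases, some cell of positive weight has $k\ge2$.

In case (a), a cell with $2k$ sides is obtained from one of at most $C^k$ dissections without digons, by replacing edges with bundles of parallel edges. Each bundle contributes a convergent geometric series, so $\Psi(R,1)$ is finite for small $R$. Moreover, $\partial_R\Psi(0,1)=q_2^\bullet q_2^\circ<1$. Thus $R-\Psi(R,1)$ attains a positive maximum, which we take as $t$. At the maximizer we have $\partial_R\Psi\le1$, and $(\star)$ gives the conditions of Definition 2.5. The choice of $t$ does not affect $M_n$.

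In cases (b) and (c), set $t=1$. The inequality $1+\Psi(R,z)\le R$ has a solution for small $z$, and none for large $z$. By Fatou's lemma, there is a largest $z$ for which it has one. At the smallest solution $R$, equality holds and $\partial_R\Psi\le1$. If $\partial_R\Psi<1$, then $(\star)$ would allow us to increase $z$. Hence giving weight $z^k$ to white faces of degree $k$ makes the model regular critical. This does not affect $M_n$, whose number of edges is fixed.

*Proof of $(\star)$ in case (b).* All face degrees are multiples of $p$, so $h$ changes by $-1$ modulo $p$ along every edge. Each edge lies on a directed $p$-cycle, so $h$ increases by exactly $p-1$ along each chord. Every black face thus has exactly one chord, and a cell is a white face of degree $pj$ with $j$ black faces attached. Therefore
$$\Psi=\sum_{j\ge1}\binom{pj-1}{j}\big(z^pR^{p-1}\big)^j .$$
This series diverges at its radius of convergence, which proves $(\star)$.

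*A criterion.* Suppose that $\Psi=F_0(R,z,y)$, where the finite vector of series $y$ is obtained by iterating $y=F(R,z,y)$. Assume that $F_0$ and $F$ have nonnegative coefficients and open domains of convergence. Assume also that each $y_i$ depends on $R$, and that $y_i$ and $\partial_Ry_i$ are finite whenever $\partial_R\Psi$ is. At such a point, let $J=\partial_yF$. The vector $\partial_Ry=\sum_{l\ge0}J^l\partial_RF$ is finite and positive, and $J^l\partial_Ry\to0$. Hence $J$ has spectral radius less than $1$. The implicit function theorem gives a positive solution at all nearby $(R,z)$. This solution bounds the iterates, so $(\star)$ holds.

*Case (a).* A **piece** is a chord, together with the part of a cell that it separates from the root side. Its class is given by the increase of $h$ along the chord and the color of the adjacent face of the piece. There are finitely many classes, and removing that face gives a polynomial system for their generating series. We keep only the classes that occur in cells of positive weight. For each of them, $\Psi$ dominates a monomial times its series. If no piece of a class contains a letter $\mathsf D$, then heights are strictly monotone along these pieces, so the class is finite and its series is a polynomial. The criterion applies to the other classes.

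*Case (c).* Give weight $\sqrt{zR}$ to each side and $z$ to each chord. The pieces whose chord increases $h$ by $j$ then have the same total weight $w_j$ for both colors. The boundary of a face is a walk whose steps $-1$ have weight $\sqrt{zR}$, and whose steps $j\ge0$ have weight $w_j$. Let $A$ be the total weight of the walks from $0$ stopped on reaching $-1$, and $G$ that of the walks from $0$ to $0$. Then
$$w_j=zA^jG,\qquad A=\sqrt{zR}+\sum_jw_jA^{j+1},\qquad G=1+G\sum_j(j+1)w_jA^j,$$
the last identity being the cycle lemma. Also, $\Psi$ counts the walks from $0$ to $0$ whose first step is $-1$, so that $\Psi=G-1-G\sum_jw_jA^j$. We obtain
$$A=\sqrt{zR}+\frac{zGA}{1-A^2},\qquad G=1+\frac{zG^2}{(1-A^2)^2},\qquad\Psi=\frac{zG^2A^2}{(1-A^2)^2},$$
and the criterion applies to $y=(A,G)$. ∎

## 5. Layer decomposition

From now on, an independent copy of $T$ is grown on each letter $\mathsf D$ of the word under consideration, and the type of a node includes the metrics $\omega$ of its faces.

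### 5.1. Paths and lines

A **path** in $\Sigma(w)$ is a finite sequence of points lying on letters. Each move is made either inside one cell, at the cost given by the local metric of that cell, or along one letter, at a cost equal to its length. For the cyclic word $\mathsf{DU}$, the infimum of the costs between two vertices is $\delta$. An **edge path** follows letters and chords from corner to corner, and its length is its number of edges.

For a letter $a$ of $w$, let $\Sigma_a$ consist of $a$ and the cells grown on it. Three facts are immediate from the definition of zipping.

- **(Z1)** If the frontier stays at height at least $m$ between two of its points $x,y$, they are joined along letters at cost at most $h(x)+h(y)-2m$.
- **(Z2)** If $\Sigma_a$ reaches height $m$, no identification above height $m$ is made through an arc that contains the frontier of $a$.
- **(Z3)** If $w'$ is a factor of $w$, paths of $\Sigma(w')$ give paths of $\Sigma(w)$ with the same cost.

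Suppose that $w$ lies at height at least $-r$. Expand only the letters $\mathsf D$ of level greater than $-r$, until none is left to expand. The word $w$ and the cells used so far form the **upper part**, and generate a $\sigma$-field $\mathcal F_r$. In the resulting word, erase the letters of level greater than $-r$. What remains is a word $w^{[r]}$, the **line** at depth $r$.

The letters $\mathsf D$ of the line form the stopping line of $(-\infty,-r]$, so they carry independent copies of $T$ given $\mathcal F_r$. Erasing excursions above $-r$ does not change the identifications between the remaining points. Hence the line and the cells grown on it form a copy of $\Sigma(w^{[r]})$, the **lower part**. Every point of the upper part at height at most $-r$ lies on the line. An arc of the frontier that joins the two parts contains a corner of the line, so the two parts meet only along the line. This has two consequences for a path that starts on $w$.

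- **(L1)** Until it first reaches height at most $-r$, the path stays in the upper part, and at that time it is on $w^{[r]}$. In particular, the costs of such paths are determined by $\mathcal F_r$.
- **(L2)** Stop the path when it first reaches height at most $-r'$, where $r'\ge r$. From its last visit to $w^{[r]}$ onwards, it is a path of $\Sigma(w^{[r]})$. We call this portion its **crossing** from depth $r$ to depth $r'$. Crossings of non-overlapping depth intervals have no move in common.

A word is **$s$-flat** if its heights lie in $[-s^{1/10},0]$. We apply this term, and the results on such words, to the line $w^{[r]}$ after translating it by $r$. The many-to-one formula and the overshoot bound give
$$\mathbf E[\#w^{[r]}]=\#w,\qquad\mathbf P(w^{[r]}\text{ is not }s\text{-flat})\le C\,\#w\,e^{-cs^{1/10}}.\tag{5}$$

**Lemma 5.1.** *Let $w$ be the cyclic word $\mathsf{DU}$, and let $n^{1/50}\le s\le n^{1/40}$. Outside an event negligible for $\mathbf P_n$, the lines $w^{[js]}$ with $1\le j\le H/s$ are all $s$-flat, and all but $Cs^2$ of them have more than $2s^4$ letters $\mathsf D$.*

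*Proof.* By the law of large numbers, we may restrict to $j\le Cn$, and by (1) we may work under $\mathbf P$. Flatness follows from (5). Suppose that a flat line has at most $2s^4$ letters $\mathsf D$. By Lemma 4.1 (i), with conditional probability at least $1/2$, none of its trees descends by $Cs^2$, and then the line $C's$ steps further down is empty. The probability of surviving $s$ such trials is at most $2^{-s}$. ∎

### 5.2. Flattening

Set
$$b_s=\lceil s^{9/10}\rceil,\qquad N_s=\lceil s^{21/10}\rceil .$$
The next lemma shows that the shape of a flat word is forgotten at depth $b_s$. The non-cyclic word $(\mathsf{DU})^Q$ is always taken with heights $0,-1$.

**Lemma 5.2.** *Let $w$ be a non-cyclic $s$-flat word with $\#w\le8N_s$. Expand the letters $\mathsf D$ of nonzero level until none is left to expand, and call **frozen** the letters $\mathsf D$ of level $0$. Let $Q$ be their number.*

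*(i) We have $\mathbf E[Q]=\#w$. Given this exploration, the frozen letters carry independent copies of $T$.*

*(ii) With probability at least $1-Cs^{-1/2}$, the line $w^{[b_s]}$ and its trees coincide with those obtained by growing the trees of the frozen letters on $(\mathsf{DU})^Q$.*

*(iii) Any $4N_s$ given letters $\mathsf D$ of $w$ produce at least $N_s$ frozen letters, with probability at least $1-C/s$.*

*Proof.* The frozen letters form the stopping line of $\{0\}$, which gives (i).

The conclusion of (ii) holds unless the exploration meets a node of level at most $-b_s$. For one initial letter, consider the explored nodes that are the first on their ancestral line to have level at most $-b_s/2$. Their expected number is the probability that $\xi$ gets there before hitting $0$, which is at most $Cs^{1/10}/b_s$. Except with probability $Ce^{-cb_s}$, they all lie above $-3b_s/4$. Each then has a descendant of level at most $-b_s$ with probability at most $Cb_s^{-2}$. The total failure probability is at most $CN_ss^{1/10}b_s^{-3}\le Cs^{-1/2}$.

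For (iii), truncate the contribution of each letter at $y=Cs^{1/5}$. By Lemma 4.1 (iii), if $C$ is large, the truncated contributions have mean at least $1/2$. They are independent, with variance at most $y$. We conclude by Chebyshev's inequality. ∎

## 6. Lower bounds on the graph distance

If the degrees of one color are bounded, then $\vec d\le Cd$ deterministically. In general, the height can change by a large amount along a single edge. We show that such edges cannot be chained efficiently, by a multiscale argument of the kind used in percolation theory.

**Lemma 6.1.** *Let $x$ be a corner of an $s$-flat word $w$, with $s$ large; if $w$ is cyclic, assume that $\#w>2s^4$. Let $w'$ be the factor that extends on each side of $x$ up to the $s^4$-th letter $\mathsf D$, or up to the end of $w$. With probability at least $1-2e^{-cs^2}$, every edge path from $x$ of length less than $s$, which stays above height $-s$ before its last vertex, is a path of $\Sigma(w')$.*

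*Proof.* Call a letter $a$ a barrier if $\Sigma_a$ reaches height $-s$. By Lemma 4.1 (ii), any $s^4$ given letters $\mathsf D$ include more than $s$ barriers, with probability at least $1-e^{-cs^2}$. Each edge lies in some $\Sigma_a$. By (Z2), no barrier lies strictly between the letters of two consecutive edges. The path thus passes at most one barrier per edge. ∎

For $a\in(0,1]$, consider the probability that some edge path of length less than $as$ leads from a given corner of $w$ to height at most $-s$. Let $\phi(s,a)$ be its supremum over all non-cyclic $s$-flat words and all corners.

**Proposition 6.2.** *There are $a>0$ and integers $s_i\ge2$, with $s_{i+1}=\lceil s_i^{1.1}\rceil$, such that $\phi(s_i,a)\le s_i^{-200}$ for all $i$.*

*Proof.* Let $s$ be large and $S=\lceil s^{1.1}\rceil$. We claim that
$$\phi(s,a)\le s^{-200}\quad\Longrightarrow\quad\phi\big(S,a(1-13s/S)\big)\le S^{-200}.\tag{6}$$
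This suffices, because $\phi(s_0,1/s_0)=0$ and $\prod_i(1-13s_i/s_{i+1})>0$ for large $s_0$.

Let $w$ be $S$-flat. By Lemma 6.1, at the cost of a stretched exponential error, we may assume that $\#w\le2S^4$. Consider the lines $w_j=w^{[js]}$ for $1\le j\le S/s-1$. By (5), they are all $s$-flat, up to another such error.

By Lemma 4.1 (iii), one letter of $w$ contributes more than $y'$ to $\#w_j$ with probability at most $CS^{2/3}y'^{-4/3}$. Set $y=s^{180}$, take $y'=y/(2S^4)$, and sum over the letters and over $j$. This gives
$$\mathbf P\big(\max_j\#w_j>y\big)\le CS^{11}y^{-4/3}\le Cs^{-227}.$$

Call $j$ bad if $w_j$ is $s$-flat, $\#w_j\le y$, and some edge path of length less than $as$ in $\Sigma(w_j)$ leads from $w_j$ to height at most $-(j+1)s$. This event belongs to $\mathcal F_{(j+1)s}$, by (L1). Since $w_j$ then has at most $3y$ corners, its conditional probability given $\mathcal F_{js}$ is at most $3y\,\phi(s,a)\le3s^{-20}$. The probability that twelve indices are bad is therefore at most
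$$(3Ss^{-20})^{12}\le Cs^{-226}.$$

Outside these events, (L2) shows that an edge path from $w$ to height at most $-S$ has length at least $(S/s-13)as$. As $S^{-200}\sim s^{-220}$, this proves (6). ∎

**Proposition 6.3.** *Outside a negligible event, $\vec d(x,y)\le Cd(x,y)+n^{1/5}$ for all vertices $x,y$ of $M_n$.*

*Proof.* Choose $s=s_i$ in $[n^{1/50},n^{1/40}]$, and let $w_j=(\mathsf{DU})^{[js]}$. Define bad indices as above, with the condition $\#w_j\le y$ replaced by $2s^4<\#w_j\le Cn$. By Lemma 6.1 and Proposition 6.2, under $\mathbf P$ each index is bad with conditional probability at most
$$Cn\big(s^{-200}+2e^{-cs^2}\big)\le Cn^{-3}.$$
It is therefore negligible that $s$ of the indices $j\le Cn$ are bad. Together with Lemma 5.1 and (L2), this gives $d(\rho,v_*)\ge a(H-Cs^3)$ outside an event negligible for $\mathbf P_n$. This is the required bound for the pair $(\rho,v_*)$.

Given the pointed hypermap, the marked edge is uniform among the $O(n)$ descending edges, and every vertex $x\ne v_*$ is the origin of one of them. The bound thus extends to all pairs $(x,v_*)$. By Lemma 2.6, we may take $v_*$ uniform in $M_n$, so it extends to all pairs. ∎

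**Corollary 6.4.** *Let $p_n(\eta)$ be the probability that some $d$-ball of $M_n$ of radius $\eta n^{1/4}$ contains at least $\eta^3n$ vertices. Then $\limsup_np_n(\eta)\to0$ as $\eta\to0$.*

*Proof.* If there is such a ball, a uniform vertex $v_*$ falls in it with probability at least $c\eta^3$. In that case, by Proposition 6.3, at least $\eta^3n$ vertices satisfy $\vec d(\cdot,v_*)\le C\eta n^{1/4}$. Let $I(r)=\mathrm{Leb}\{Z-\min Z\le r\}$. Corollary 2.8 (i) gives
$$\limsup_np_n(\eta)\le C\eta^{-3}\,\mathbb P\big(I(C\eta)\ge c\eta^3\big).$$
By [LG10, Section 6], we have $\mathbb E[I(r)^k]\le C_kr^{4k-1}$ for every integer $k\ge1$. Markov's inequality with $k=5$ bounds the right-hand side by $C\eta$. ∎

## 7. Asymptotic proportionality of the distances

### 7.1. Approximate subadditivity

Consider the word $w=(\mathsf{DU})^{2N_s}$. Let $o$ be the corner of $w^{[b_s]}$ that separates the descendants of its two halves. We define $X_s$ as the infimum of the costs of the paths **of the lower part** $\Sigma(w^{[b_s]})$ that lead from $o$ to height at most $-s$. If that height is not reached, we set $X_s=s$. By (Z1), we always have $X_s\le s$.

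**Lemma 7.1.** *Let $w$ be a non-cyclic $s$-flat word with $4N_s$ letters $\mathsf D$ on each side of a corner $x$. Let $Y$ be the infimum of the costs of the paths of $\Sigma(w)$ from $x$ to height at most $-s$, with $Y=s$ if there is none. Then $\mathbf E[Y]\le\mathbf E[X_s]+Cs^{9/10}$.*

*Proof.* Apply Lemma 5.2. Build a copy of $X_s$ from the $N_s$ frozen letters nearest to $x$ on each side, adding independent trees if there are too few. With probability at least $1-Cs^{-1/2}$, no tree is added, and the line used in this copy is a factor of $w^{[b_s]}$. Moreover, $x$ lies in the erased portion based at $o$, so it is joined to $o$ at cost at most $b_s$. Thus $Y\le X_s+b_s$ on this event, while $Y\le s$ always. ∎

We will repeat this step along successive lines. Let $w$ be a word, possibly cyclic. Let $r_j=r_0+js$ and $w_j=w^{[r_j]}$, and let $z_0$ be an $\mathcal F_{r_0}$-measurable corner of $w_0$. The **descent with step $s$** builds a corner $z_j$ of $w_j$, for as long as height $-r_j$ is reached.

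The **window** at step $j$ is the factor of $w_j$ that extends on each side of $z_j$ up to the $4N_s$-th letter $\mathsf D$, or up to the end of $w_j$. The step is **regular** if $w_j$ is $s$-flat and the window has $8N_s$ distinct letters $\mathsf D$. There are two cases.

- If the step is regular and the trees of the window reach height $-r_{j+1}$, we follow a path that is optimal within $1$ in the space of the window. We then slide along a letter to a corner $z_{j+1}$.
- Otherwise, we take for $z_{j+1}$ the base of the erased portion that contains $z_j$, or $z_j$ itself if it lies on $w_{j+1}$. This costs at most $s$, by (Z1).

By (L1), the choices can be made so that $z_{j+1}$ and the cost $\chi_j$ of the step are $\mathcal F_{r_{j+1}}$-measurable. We always have $\chi_j\le s+2$, and Lemma 7.1 gives
$$\mathbf E[\chi_j\mid\mathcal F_{r_j}]\le\mathbf E[X_s]+Cs^{9/10}\quad\text{at regular steps.}\tag{7}$$

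**Proposition 7.2.** *There is a constant $\mathbf c\in[0,1]$ such that $X_s/s\to\mathbf c$ in $L^1$.*

*Proof.* Let $s$ be large and $s^2\le S\le s^4$. In the setting that defines $X_S$, run the descent with step $s$ from $r_0=b_S$ and $z_0=o$, for $J=\lceil(S-b_S)/s\rceil\le S/s$ steps. We claim that all steps are regular, except with probability $Cs^{-9/10}$.

Up to a stretched exponential error, all the lines are $s$-flat, by (5). Up to another such error, each half of $(\mathsf{DU})^{2N_S}$ has a descendant of level at most $-2S$, by Lemma 4.1 (ii). Let $a_j^-$ and $a_j^+$ be the ancestors on $w_j$ of these two descendants. Their trees descend by more than $S/2$.

On the other hand, the window at step $j$ is $\mathcal F_{r_j}$-measurable. By Lemma 4.1 (i), the probability that some window contains a letter whose tree descends by $S/2$ is at most
$$CJN_s/S^2\le Cs^{-9/10}.$$
Outside this event, no window contains $a_j^\pm$. By induction, $z_j$ and its window lie between $a_j^-$ and $a_j^+$. So no window reaches an end of $w_j$, and the claim follows.

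When all steps are regular, $X_S\le\sum_{j<J}\chi_j$. With $m_s=\mathbf E[X_s]/s$, the bound (7) gives
$$m_S\le m_s+Cs^{-1/10}\qquad\text{for }s^2\le S\le s^4 .$$
Any $S\ge s^2$ is reached from $s$ by repeated squaring, followed by one such step. The errors are summable, so $m_S\le m_s+C's^{-1/10}$ for all $S\ge s^2$. Hence $\limsup m_s\le\liminf m_s$, and $m_s$ has a limit $\mathbf c$.

Finally, take $s=\lfloor\sqrt S\rfloor$. Azuma's inequality and (7) show that $\mathbf P(X_S>(\mathbf c+\varepsilon)S)\to0$ for every $\varepsilon>0$. As $X_S/S$ is bounded and its mean tends to $\mathbf c$, it converges to $\mathbf c$ in $L^1$. ∎

The lower bound on $X_s$ extends to all starting points at once. Given $\varepsilon>0$, we say that an $s$-flat word $w$ is **fast** if some path of $\Sigma(w^{[b_s]})$ of cost less than $(\mathbf c-\varepsilon)s$ leads from $w^{[b_s]}$ to height at most $-s$.

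**Lemma 7.3.** *Fix $\varepsilon,\Lambda>0$. The probability that $w$ is fast tends to $0$ as $s\to\infty$, uniformly over the non-cyclic $s$-flat words with $\#w\le\Lambda s^2$.*

*Proof.* By Lemma 5.2, Markov's inequality and (Z3), it suffices to treat $w=(\mathsf{DU})^{\Lambda's^2}$ for each fixed integer $\Lambda'$. Cut $w$ into blocks of about $\lambda s^2$ letters $\mathsf D$. This also cuts $w^{[b_s]}$ into blocks.

Extend $w$ on both sides, so that each block end is the center of a copy of $(\mathsf{DU})^{2N_s}$ containing $w$. We obtain $O(\Lambda'/\lambda)$ copies of $X_s$. By Proposition 7.2, they all exceed $(\mathbf c-\varepsilon/2)s$ with probability tending to $1$.

Call a letter $a$ of $w^{[b_s]}$ deep if $\Sigma_a$ reaches height $-\varepsilon s/8$. Suppose that no block has two deep letters. By (Z1), every point of $w^{[b_s]}$ is then joined, in the lower part, to one end of its block at cost at most $\varepsilon s/4+1$. So if $w$ is fast and $s$ is large, one of the copies of $X_s$ is less than $(\mathbf c-\varepsilon/2)s$.

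It remains to bound the probability that some block has two deep letters. Set $u=C(\varepsilon s)^{-2}$. The probability that this happens for descendants of two different letters of $w$ is at most
$$C(\Lambda'/\lambda)(\lambda s^2u)^2\le C\Lambda'\lambda\varepsilon^{-4}.$$
Now let $Q$ be the number of descendants on $w^{[b_s]}$ of one letter of $w$. Up to the error in (5), two of them are deep with probability at most
$$\mathbf E[\min(1,Q^2u^2)]\le u\,\mathbf E[Q;Q>y]+u^2y .$$
With $y=s^{19/10}$, this is $o(s^{-2})$, by Lemma 4.1 (iii). We sum over the letters of $w$, let $s\to\infty$, and then let $\lambda\to0$. ∎

### 7.2. Finite hypermaps

In this subsection, $w$ is the cyclic word $\mathsf{DU}$, and $\ell=n^{1/4}$. Under $\mathbf P_n$, the ratio $H/\ell$ converges in distribution to $-\gamma\min Z>0$.

**Proposition 7.4.** *For every $\varepsilon>0$, $\mathbf P_n(\delta(\rho,v_*)>\mathbf cH+\varepsilon\ell)\to0$. Moreover, $\mathbf c>0$.*

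*Proof.* Run the descent with step $s=\lfloor n^{1/40}\rfloor$ and $r_0=s$. Going from $\rho$ to the first line costs at most $s$, and so does going from the last line to $v_*$. By Lemma 5.1, the irregular steps cost $O(s^3)$ in total.

Consider the martingale that sums $\chi_j-\mathbf E[\chi_j\mid\mathcal F_{r_j}]$ over the regular steps. By Azuma's inequality, under $\mathbf P$ it exceeds $n^{1/5}$ within the first $n^{1/3}/s$ steps with probability at most $\exp(-cn^{1/15}/s)$. This is negligible. By (7), with $\mathbf P_n$-probability tending to $1$,
$$\delta(\rho,v_*)\le(m_s+Cs^{-1/10})H+2n^{1/5}.$$
This proves the first assertion. Since $\delta\ge\kappa d$, Proposition 6.3 then forces $\mathbf c>0$. ∎

Lemma 7.3 comes with no rate, so the lower bound needs a sharper comparison between $\mathbf P_n$ and $\mathbf P$.

**Lemma 7.5.** *Let $\varepsilon,\varepsilon'>0$ and $r=\lceil\varepsilon\ell\rceil$. There is a constant $C(\varepsilon,\varepsilon')$ such that, for large $n$, every event $\mathcal E$ determined by $w^{[r]}$ and its trees satisfies*
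$$\mathbf P_n(\mathcal E)\le\varepsilon'+C(\varepsilon,\varepsilon')\,\ell^2\,\mathbf P(\mathcal E).$$

*Proof.* Let $\mathcal G$ be the event that the prefix is $\lambda$-good, and that all nodes outside the prefix, as well as their ancestors, have level greater than $-r/2$. The contour visits all these nodes after the prefix has been explored. Since $Z$ is continuous and $Z_1=0$, we can choose $\theta$ and then $\lambda$ so that $\mathbf P_n(\mathcal G)\ge1-\varepsilon'$ for large $n$.

Let $\mathcal A$ be the set of prefixes of the trees in $\mathcal E\cap\mathcal G$. By (2),
$$\mathbf P_n(\mathcal E\cap\mathcal G)\le C\ell^2\,\mathbf P(\text{prefix}\in\mathcal A).$$
Under $\mathbf P$, a prefix in $\mathcal A$ is completed by $O(\ell^2)$ independent trees, whose roots have level greater than $-r/2$. By Lemma 4.1 (i), with probability bounded below, none of them reaches level $-r$. In that case the line and its trees are those determined by the prefix, so $\mathcal E$ holds. Thus $\mathbf P(\text{prefix}\in\mathcal A)\le C\,\mathbf P(\mathcal E)$. ∎

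**Proposition 7.6.** *For every $\varepsilon\in(0,\mathbf c)$, $\mathbf P_n\big(\delta(\rho,v_*)<(\mathbf c-\varepsilon)(H-3\varepsilon\ell)\big)\to0$.*

*Proof.* Fix $\varepsilon'>0$, and choose $A$ such that $\mathbf P_n(H>A\ell)\le\varepsilon'$ for large $n$. Let $\eta<\varepsilon$ be small, and set $s=\lfloor\eta\ell\rfloor$ and $w_j=w^{[js]}$. We only consider the indices $j$ with $\varepsilon\ell\le js\le A\ell$; there are $O(A/\eta)$ of them. Such an index is **relevant** if $js\le H-\varepsilon\ell$. A letter is plump if its tree is $s$-plump.

We exclude four events, all determined by $w^{[r]}$ and its trees, where $r=\lceil\varepsilon\ell\rceil$. Note that $w^{[r]}$ is nonempty with $\mathbf P$-probability at most $C(\varepsilon\ell)^{-2}$. The constants below may depend on $\varepsilon$ and $A$.

- $\mathcal E_1$: some $w_j$ is not $s$-flat, or has $\#w_j>\Lambda s^2$. By (5), $\ell^2\mathbf P(\mathcal E_1)\le C/(\Lambda\eta^3)+o(1)$.

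- $\mathcal E_2$: for some relevant $j$, the line $w_j$ is $s$-flat and $\#w_j<\eta^{1/2}\ell^2$. Stop at the first index for which $w_j$ is $s$-flat with $1\le\#w_j<\eta^{1/2}\ell^2$. On $\mathcal E_2$, one of the trees of this line descends by $\varepsilon\ell/2$. By Lemma 4.1 (i), $\ell^2\mathbf P(\mathcal E_2)\le C\eta^{1/2}$.

- $\mathcal E_3$: some $w_j$ has $\#w_j\ge\eta^{1/2}\ell^2$, but fewer than $c\eta^{-3/2}$ plump letters. If $c$ is small, Lemma 4.1 (ii) and a binomial estimate give $\ell^2\mathbf P(\mathcal E_3)\le C\eta^{-1}\exp(-c\eta^{-3/2})$.

- $\mathcal E_4$: some $s$-flat $w_j$ with $\#w_j\le\Lambda s^2$ has a plump letter $a$ such that the non-cyclic word $w_j\setminus a$, obtained by deleting $a$, is fast. Given $\mathcal F_{js}$ and the letter $a$, these two properties are independent. The first has probability at most $Cs^{-2}$, and the second has probability $o(1)$ by Lemma 7.3. Summing over $a$ and $j$, we get $\ell^2\mathbf P(\mathcal E_4)\to0$ for fixed $\eta,\Lambda$.

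Choose $\eta$ small, and then $\Lambda$ large. By Lemma 7.5, the union of the four events has $\mathbf P_n$-probability at most $2\varepsilon'$ for large $n$. Assume that none of them occurs, and that $H\le A\ell$.

Take a path from $\rho$ to $v_*$ and a relevant index $j$. Consider the crossing from depth $js+b_s$ to depth $(j+1)s$, and suppose that it costs less than $(\mathbf c-\varepsilon)s$.

We claim that this crossing meets $\Sigma_a$ for every plump letter $a$ of $w_j$. Indeed, $\Sigma_a$ reaches height $-(j+1)s$, while the crossing stays above that height before its last point. If it avoided $\Sigma_a$, it would be a path in the space of $w_j\setminus a$, by (Z2). That word would then be fast, and $\mathcal E_4$ would occur.

The crossing has $d$-diameter at most $s/\kappa$. By (Z1), each plump $\Sigma_a$ has $d$-diameter $O(Ks)$. It also has at least $s^4$ leaves, and distinct leaves give distinct vertices. We thus find a ball of radius $C\eta n^{1/4}$ that contains at least
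$$c\eta^{-3/2}s^4\ge c'\eta^{5/2}n$$
vertices. By Corollary 6.4, this has probability at most $\varepsilon'$ for large $n$, if $\eta$ was chosen small enough.

Hence, with probability at least $1-4\varepsilon'$, for every path from $\rho$ to $v_*$, the crossings associated with the relevant indices all cost at least $(\mathbf c-\varepsilon)s$. They have no move in common, and there are at least $(H-3\varepsilon\ell)/s$ of them. ∎

*Proof of Theorem 1.2.* By Propositions 7.4 and 7.6, $(\delta(\rho,v_*)-\mathbf c\,\vec d(\rho,v_*))/\ell\to0$ in $\mathbf P_n$-probability. Call a pair of vertices $(x,y)$ good if $|\delta(x,y)-\mathbf c\,\vec d(x,y)|\le\varepsilon\ell$.

The marked edge is uniform among the $O(n)$ descending edges, and each $x\ne v_*$ is the origin of one of them. So the proportion of vertices $x$ for which $(x,v_*)$ is not good tends to $0$ in probability. By Lemma 2.6, the proportion of pairs of vertices of $M_n$ that are not good tends to $0$ as well.

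By Corollary 2.8 (ii), with probability tending to $1$, every pair $(x,y)$ then admits a good pair $(x',y')$ with $d(x,x')\le\varepsilon\ell$ and $d(y,y')\le\varepsilon\ell$. Replacing $(x,y)$ by $(x',y')$ changes $\delta$ by at most $2\varepsilon\ell$. By Proposition 6.3, it changes $\vec d$ by at most $2C\varepsilon\ell+2n^{1/5}$. As $\varepsilon$ is arbitrary, the theorem follows. ∎

This completes the proof of Theorem 3.1. Together with Proposition 4.2, it gives Theorem 1.1.

## 8. The Riemannian distance and the Ising model

Realize each face of degree $k\ge3$ as a regular Euclidean polygon with unit sides, and each face of degree $k\le2$ as a disc of perimeter $k$. Gluing these faces gives a surface $S(M_n)$, with its **Riemannian distance** $d^R$.

**Corollary 8.1.** *For regular critical weights, $n^{-1/4}\cdot(S(M_n),d^R)$ converges in distribution to a positive multiple of the Brownian map, for the Gromov–Hausdorff distance. The same holds for $V(M_n)$ with the first-passage percolation distance given by i.i.d. edge lengths in $[\kappa,1]$. These convergences hold jointly with that of Theorem 3.1.*

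*Proof.* The radial projection of a regular polygon onto its circumcircle is bi-Lipschitz, uniformly in $k$. Chords are therefore uniformly comparable to boundary arcs, so $d^R$ is a local metric. Every point of $S(M_n)$ is within distance $\Delta$ of a vertex.

For first-passage percolation, let each black face carry the lengths of its edges, with the weighted arc distance, and give white faces the usual arc distance. This is again a local metric. The convergences are joint by Theorem 1.2. ∎

When the black faces are digons, $\vec d$ is the graph distance of an ordinary map. Theorem 1.2 thus also extends the first-passage percolation theorems of [CLG19, Leh19] for triangulations and quadrangulations to $p$-angulations, for every $p\ge3$.

Finally, fix a nonzero, finitely supported sequence $(q_k)_{k\ge3}$ of nonnegative weights, and $\nu\in(0,1)$. Let $I_n$ be a rooted planar map with $n$ vertices and a spin $\pm$ on each face, sampled proportionally to
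$$\nu^{\#\{\text{edges with equal spins on both sides}\}}\prod_fq_{\deg f}.$$
This is the **antiferromagnetic Ising model** on a random map.

**Corollary 8.2.** *For every $\nu\in(0,1)$, the space $n^{-1/4}\cdot(V(I_n),d)$ converges in distribution to a positive multiple of the Brownian map.*

*Proof.* We use the classical correspondence of [BMS02]. Set $q_2^\bullet=q_2^\circ=\nu$, and $q_k^\bullet=q_k^\circ=(1-\nu^2)^{k/2}q_k$ for $k\ge3$. These weights fall under case (a) of Theorem 1.1.

Collapsing the digons of a hypermap gives a map with spins, with the same vertices and the same graph distance. An edge between equal spins comes from an odd number of digons, of total weight $\nu/(1-\nu^2)$. Any other edge comes from an even number of digons, of total weight $1/(1-\nu^2)$. The collapsed map therefore has the law of $I_n$, provided that hypermaps are rooted at a corner of a face of degree at least $3$.

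This change of rooting biases the unrooted $M_n$ by the number of such corners divided by the number of edges. This ratio is bounded, and it converges to a positive constant by the law of large numbers. The bias thus vanishes in total variation, and Theorem 1.1 applies. ∎

The ferromagnetic regime $\nu>1$ does not correspond to summable nonnegative hypermap weights, and is not covered by our argument.
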